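\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem{remark}[teo]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\Pf}{\operatorname{Pf}}

\title{Frequency Modules, Soft Shift Spaces and\\ the Exact Range of Gap-Labelling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An ergodic measure on a free minimal Cantor $\Z^d$-system, or on the hull of a perfect tiling of $\R^d$, determines two subgroups $F\subset G$ of $\R$: the frequency module and the group of gap labels. The gap-labelling conjecture asserts that $G=F$. We determine, in every dimension, all the pairs $(F,G)$ that occur, and we realize each of them by a uniquely ergodic perfect tiling. For $d=2n+1$ the only relation between the two groups is $n!\,G\subset F$. For $d=2n$ there are further restrictions, which depend on the multiplicative properties of $F$ inside $\R$. We deduce a gap-labelling theorem that is optimal for each individual frequency module. For example, for $\Z^4$-systems one has $G=F$ whenever $F$ is a ring, and when $F=\Z+\theta\Z$ the equality can fail if and only if $\theta$ is a quadratic irrational whose primitive minimal polynomial has an even leading coefficient.
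\end{abstract}

\section{Introduction}

The integrated density of states of an aperiodic solid is constant across a spectral gap. Bellissard \cite{Be} showed that its value there belongs to a countable group $G$, the range of the trace on the $K_0$-group of the $C^*$-algebra of the hull. For transversally totally disconnected hulls it was conjectured \cite{BHZ} that $G$ is the group $F$ generated by the frequencies of patches. This is true for $d\le3$ \cite{BKL}. The equality $G=F$ in all dimensions is the main theorem of Bellissard, Benedetti and Gambaudo \cite{BBG} for tilings, and of Benameur and Oyono-Oyono \cite{BO} and Kaminker and Putnam \cite{KaP} for $\Z^d$-actions.

These arguments need the top component of the Chern character to be integral. In \cite{BBG} this is the last step, where that component is identified with a Chern class. Akkermans, Don, Rosenberg and Schochet \cite{ADRS} stressed that denominators appear from dimension $4$ on. Liu, Rosenberg and Trevi\~no \cite{LRT} found a four-dimensional tiling for which integrality breaks down, though only through torsion classes, which the trace does not see. Integrality does hold for principal solenoidal tori \cite{BM}. Matui \cite{Ma}, to whom we refer for the status of the problem, has recently proved that $G\subset\frac12F$ for free actions of $\Z^4$ and $\Z^5$.

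Here we ask exactly what $F$ tells us about $G$, and answer by listing all possible pairs $(F,G)$. The list shows that the equality $G=F$ has to be corrected for every $d\geq4$. It also shows that in even dimensions the right correction is not a universal denominator, and it gives new cases in which the equality is true.

\subsection{Frequencies, labels and forms}

A {\it Cantor system} will be a free minimal action of $\Z^d$ on a Cantor set $X$, together with an ergodic invariant probability measure $\mu$. It is {\it strictly ergodic} if there is no other invariant probability measure. With $\tau_\mu$ the trace defined by $\mu$, put
$$F(X)=\mu\bigl(C(X,\Z)\bigr),\qquad G(X)=\tau_{\mu*}K_0\bigl(C(X)\rtimes\Z^d\bigr).$$
These are countable dense subgroups of $\R$, with $1\in F(X)\subset G(X)$. From now on $F$ denotes a countable dense subgroup of $\R$ containing $1$.

As in \cite{BBG}, a tiling is {\it perfect} if it is aperiodic, repetitive, and has finitely many patches of each size up to translation. A free minimal subshift over a finite alphabet defines a perfect tiling by marked unit cubes, with the same two groups.

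Let $\Lambda=\bigoplus\Lambda^k$ be the real exterior algebra on $e_1,\dots,e_d$. Its elements are called {\it forms}, and $\Lambda^d$ is identified with $\R$. The forms with integer coefficients make up a subring $\Lambda_\Z$. For $S\subset\Lambda$, let $[S]\subset\R$ be the group generated by all coefficients of all elements of $S$. If $d=2n$ and $w\in\Lambda^2$, then $\Pf(w)=w^n/n!$ is the Pfaffian.

\begin{defi}
A form, or a set of forms, is {\it $F$-integral} if the subring $S$ of $\Lambda$ that it generates satisfies $[S]\subset F$.
\end{defi}

For an even form $\kappa=\sum\kappa_j$, with $\kappa_j\in\Lambda^{2j}$, define its exterior powers $\lambda^k\kappa$ and its {\it Chern forms} $c_i(\kappa)\in\Lambda^{2i}$ by the formulas that hold for a Chern character:
$$\sum_{k\ge0}t^k\lambda^k\kappa=\exp\Bigl(\sum_{k\ge1}\frac{(-1)^{k-1}t^k}{k}\sum_jk^j\kappa_j\Bigr),\qquad
\sum_{i\ge0}c_i(\kappa)=\exp\Bigl(\sum_{j\ge1}(-1)^{j-1}(j-1)!\,\kappa_j\Bigr).$$
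A {\it $\lambda$-ring of forms} is a unital subring of $\Z\oplus\Lambda^2\oplus\Lambda^4\oplus\cdots$ that is stable under all the $\lambda^k$.

\subsection{Main results}

Define a group $F_d\supset F$ by
\begin{align*}
F_{2n+1}&=\frac1{n!}\,F,\\
F_{2n}&=\frac1{(n-1)!}\Bigl\langle\,\frac{w^m}{m}\ :\ m\text{ divides }n,\ \ w\in\Lambda^{2n/m}\text{ is $F$-integral}\,\Bigr\rangle,
\end{align*}
where the angle brackets denote the subgroup of $\R$ generated. The terms with $m=1$ contribute $F/(n-1)!$.

\begin{teo}[Gap-labelling theorem]\label{T1}
Every Cantor system with $F(X)=F$ satisfies $G(X)\subset F_d$. For every $F$ and every $d$, no smaller group has this property.
\end{teo}

The full answer is the following.

\begin{teo}[Range of gap-labelling]\label{T2}
Let $G\supset F$ be a countable subgroup of $\R$. The following are equivalent.
\begin{itemize}
\item[(a)] Some Cantor $\Z^d$-system has $F(X)=F$ and $G(X)=G$.
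\item[(b)] Some free strictly ergodic $\Z^d$-subshift has $F(X)=F$ and $G(X)=G$.
\item[(c)] If $d=2n+1$: $n!\,G\subset F$.

If $d=2n$: $G=F+[\Kk]$ for some $\lambda$-ring of forms $\Kk$ whose Chern forms make up an $F$-integral set.
\end{itemize}
The pairs attached to perfect tilings of $\R^d$ with an ergodic measure are exactly the multiples $(\alpha F,\alpha G)$, $\alpha>0$, of these pairs.
\end{teo}

The even-dimensional condition has concrete consequences.

\begin{cor}\label{C}
For Cantor $\Z^d$-systems with frequency module $F$:
\begin{itemize}
\item[(i)] The equality $G=F$ holds for all of them if and only if $F=pF$ for every prime $p<d/2$ and, in case $d/2$ is a prime, $\Pf(w)\in F$ for every $F$-integral $w\in\Lambda^2$.
\item[(ii)] If $F$ is a subring of $\R$, a group $G\supset F$ occurs if and only if $\lfloor\frac{d-1}2\rfloor!\,G\subset F$. In particular $G=F$ when $d=4$.
\item[(iii)] If $d=4$, the groups that occur are the groups $F+\langle\Pf(w):w\in W\rangle$, where $W$ is an $F$-integral subgroup of $\Lambda^2$.
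\item[(iv)] Let $d=4$ and $F=\Z+\theta\Z$. If $\theta$ is a quadratic irrational whose primitive minimal polynomial has an even leading coefficient $a$, exactly two groups occur, namely $F$ and $F+\frac a2\theta^2\Z$. For every other irrational $\theta$ one has $G=F$.
\end{itemize}
\end{cor}

Thus in dimension $4$ the module $\Z+\sqrt2\,\Z$ forces $G=F$, while the module $\Z+\frac1{\sqrt2}\Z$ allows the extra label $\frac12$.

The restrictions on $(F,G)$ are short to prove. Most of the paper is spent on showing that there are no others, which requires control of $F(X)$ and $G(X)$ from above as well as from below.

\medskip
\noindent$\bullet$ Section \ref{S2} recalls the cohomological description of the two groups.

\noindent$\bullet$ Section \ref{S3} introduces {\it soft} shift spaces, in which any pattern can be glued into any other, and a homotopy invariant part of their cohomology.

\noindent$\bullet$ Section \ref{S4} constructs a soft shift space that carries universal $K$-theory classes with prescribed Chern forms.

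\noindent$\bullet$ Section \ref{S5} turns it, by a projective limit, into a strictly ergodic system with frequency module $F$, without changing its cohomology below degree $d$.

\noindent$\bullet$ Section \ref{S6} encodes this system in a finite alphabet.

\noindent$\bullet$ Section \ref{S7} computes the gap labels and proves the statements above.

\begin{remark}
1) The multiplicativity of the Ruelle--Sullivan map, which lies behind the even-dimensional restrictions, is due to Kellendonk and Putnam \cite{KeP}. The use of the full shift as an interval for homotopies is found in Poirier and Salo \cite{PS}, and our null classes are discrete null Lagrangians. The model of Section \ref{S4} is patterned on the differential function complexes of \cite{HS}; finite homotopy fibres are used to keep lifts bounded as in \cite{CDMW}. Section \ref{S5} adapts the replacement of names used in Jewett--Krieger theorems \cite{We}. Section \ref{S6} is a variant, preserving frequencies, of the symbolic extension of a system of zero entropy \cite{BFF}.

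2) For odd $d$, condition (c) is necessary for every invariant measure, ergodic or not. For even $d$ we do not treat non-ergodic measures.
\end{remark}

\section{The Ruelle--Sullivan map}\label{S2}

Let $\Z^d$ act on a compact metrizable totally disconnected space $X$, and let $\Omega_X=(\R^d\times X)/\Z^d$, a bundle over the torus $\T^d$. For an abelian group $A$, let $C(X,A)$ be the group of locally constant functions, and put
$$H^j(X;A)=\check H^j(\Omega_X;A)=H^j\bigl(\Z^d;C(X,A)\bigr).$$
We omit $A$ when $A=\Z$. These groups are computed by the cubical cochain complex $C(X,A)\otimes\Lambda_\Z$. In particular $H^d(X;A)$ is the group of coinvariants of $C(X,A)$.

All measures below are invariant probability measures. Integrating the coefficients of a cocycle against a measure $\mu$ gives the Ruelle--Sullivan map $\RS_\mu:H^*(X;\R)\to\Lambda$. It is the identity on $H^*(\T^d;\Z)=\Lambda_\Z$. For a Cantor system it sends integral classes to forms with coefficients in $F(X)$, and $H^d(X)$ onto $F(X)$. We use two known results.
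\begin{itemize}
\item[(R1)] If $\mu$ is ergodic, $\RS_\mu$ is a ring homomorphism \cite{KeP}.
\item[(R2)] $G(X)=\RS_\mu\bigl(\ch^{(d)}K^d(\Omega_X)\bigr)$, where $\ch^{(d)}$ is the component of cohomological degree $d$ of the Chern character.
\end{itemize}
The second is Connes' Thom isomorphism with its trace formula \cite{Co}; see \cite{KaP,ADRS}. It involves no integrality statement. The same descriptions of the two groups hold for the hull of a perfect tiling \cite{BBG}.

Finally, $\Omega_X$ is a projective limit of finite $d$-dimensional cubical complexes. For a subshift, the $k$th complex can be taken to depend only on the set of patterns of side $k$. On its top cohomology, $\RS_\mu$ is evaluation on the cycle given by the frequencies of these patterns, as in \cite{BBG}.

\section{Soft shift spaces}\label{S3}

A {\it shift space} is a nonempty closed invariant subset of $\mathcal A^{\Z^d}$, where the alphabet $\mathcal A$ is compact, metrizable and totally disconnected. The word {\it subshift} is reserved for finite alphabets. A {\it map} of shift spaces is a continuous equivariant map for which the output at a site depends only on the input within a fixed distance. Distances in $\Z^d$ are measured in the sup norm. We write $\Sigma=\{0,1\}^{\Z^d}$.

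\subsection{Null classes and homotopy}

\begin{defi}
A {\it move} of $X$ is a pair $x,x'\in X$ that differ at finitely many sites. Its {\it effect} on $h\in C(X,A)$ is the finite sum $\sum_{u\in\Z^d}\bigl(h(ux')-h(ux)\bigr)$, which depends only on the class of $h$ in $H^d(X;A)$. The class is {\it null} if every move has effect $0$ on it. The null classes form a group $N(X;A)$. We put
$$\bh^j(X;A)=H^j(X;A)\quad(j<d),\qquad \bh^d(X;A)=N(X;A).$$
\end{defi}

Maps send moves to moves, so $\bh^*$ is a functor. {\it Homotopy} is the equivalence relation on maps $X\to X'$ generated by declaring equivalent the restrictions of a map $X\times\Sigma\to X'$ to the two constant configurations of $\Sigma$.

\begin{lem}\label{hom}
The projection $X\times\Sigma\to X$ induces an isomorphism on $\bh^*(\,\cdot\,;A)$. Hence homotopic maps agree on $\bh^*$. Moreover $H^d(X\times\Sigma)/N(X\times\Sigma)$ has infinite rank.
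\end{lem}

\begin{proof}
For $t\in\Sigma$ and a finite set $U\subset\Z^d$, put $t^U=\prod_{u\in U}t(u)$. Then
$$C(X\times\Sigma,A)=\bigoplus_UC(X,A)\,t^U.$$
The group $\Z^d$ permutes the nonempty sets $U$ freely. The sum of the corresponding terms is therefore a module of the form $\Z[\Z^d]\otimes B$, which has cohomology only in degree $d$. This settles the degrees $j<d$.

A class of degree $d$ has a representative $\sum h_Ut^U$ in which no two sets $U$ are translates. For finitely supported $t$, the effect of the move from $(x,0)$ to $(x,t)$ is
$$\sum_{U\ne\emptyset}\sum_uh_U(ux)\,(ut)^U.$$
The monomials $(ut)^U$ are pairwise distinct. If the class is null, it follows that $h_U=0$ for $U\neq\emptyset$, and then $h_\emptyset$ is null on $X$. The same computation shows that the $t^U$, one for each translation class of nonempty sets, are independent modulo null classes. Injectivity holds because the projection has a section.
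\end{proof}

Let $\bR$ be the simplicial set of the standard triangulation of $\R^d$. Its $p$-simplices are the chains $u_0\le\dots\le u_p\le u_0+(1,\dots,1)$ in $\Z^d$. For a simplicial shift space $X_\bullet$, let $H^*(X_\bullet;A)$ be the total cohomology of the double complex of $\Z^d$-invariant locally constant functions $\bR_p\times X_q\to A$.

\begin{lem}\label{simp}
Suppose that the degeneracies $X_0\to X_q$ are homotopy equivalences. Then the map $H^j(X_\bullet;A)\to H^j(X_0;A)$ is bijective for $j<d$. For $j=d$ it is injective, and its image contains $N(X_0;A)$.
\end{lem}

\begin{proof}
Consider the spectral sequence with $E_1^{q,j}=H^j(X_q;A)$. By Lemma \ref{hom}, the cosimplicial groups $\bh^j(X_\bullet;A)$ are constant. Hence for $j<d$ we have $E_2^{0,j}=H^j(X_0;A)$, and $E_2^{q,j}=0$ for $q>0$. This proves the first claim, and identifies $H^d(X_\bullet;A)$ with $E_2^{0,d}$. That group is the equalizer of the two maps $H^d(X_0;A)\to H^d(X_1;A)$, and these maps agree on null classes.
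\end{proof}

\begin{lem}\label{desc}
Let $\pi:X'\to X$ be a surjective map. Suppose that every move of $X$ lifts to a move of $X'$, and that the two projections $X'\times_XX'\to X'$ are homotopic over $X$. Then $\pi$ induces an isomorphism on $\bh^*(\,\cdot\,;A)$.
\end{lem}

\begin{proof}
Let $X'_q$ be the fibre product of $q+1$ copies of $X'$ over $X$. The sequence
$$0\to C(X,A)\to C(X'_0,A)\to C(X'_1,A)\to\cdots$$
is exact, being a direct limit of the corresponding sequences for surjections of finite sets. So $H^*(X'_\bullet;A)=H^*(X;A)$. The diagonals $X'\to X'_q$ are homotopy equivalences, so Lemma \ref{simp} applies. Finally, since moves lift, a class on $X$ is null exactly when its pull-back is null.
\end{proof}

\subsection{Gluing}

\begin{defi}
A shift space $X$ is {\it soft} if there is an integer $r\geq1$ such that:
\begin{itemize}
\item[(S1)] a configuration that agrees on each ball of radius $r$ with some element of $X$ belongs to $X$;
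\item[(S2)] for all $x,x'\in X$ and every box $Q\subset\Z^d$, some element of $X$ agrees with $x'$ on $Q$ and with $x$ at all sites at distance more than $r$ from $Q$.
\end{itemize}
\end{defi}

By (S1), modifications of a point of $X$ on sets more than $2r$ apart can be carried out independently of one another.

\begin{lem}\label{mean}
If $X$ is soft, a function $h\in C(X,\R)$ is null if and only if it has the same integral for all measures.
\end{lem}

\begin{proof}
If $h$ is null, (S2) shows that its sums over a large cube, along any two orbits, differ by at most a constant times the size of the boundary of the cube. So all integrals agree.

Conversely, let a move $(x,x')$ have nonzero effect, and let $Q$ be a box containing a wide neighbourhood of the sites where $x$ and $x'$ differ. By softness, some $y\in X$ shows the pattern $x|_Q$ at every point of a sufficiently sparse lattice. Replacing all these patterns by $x'|_Q$ gives $y'\in X$. The averages of $h$ over large cubes along $y$ and $y'$ differ in the limit by the effect divided by the covolume of the lattice. Passing to a subsequence gives two measures with different integrals.
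\end{proof}

The common integral of a null class is called its {\it mean}.

\begin{defi}
A soft shift space $X$ is {\it $F$-admissible} if the mean of every class of $N(X)$ lies in $F$, and the reduction $N(X)\to N(X;\Z/p)$ is onto for every prime $p$.
\end{defi}

\section{Soft models of classifying spaces}\label{S4}

Let $Y$ be a product of at most countably many copies of $BU$, or of $SU$. Its cohomology and $K$-theory will mean the direct limits over finite subproducts. The ring $H^*(Y;\Z)$ is a polynomial or exterior algebra on the standard generators $c_i$, whose degrees $k_i$ are at least $2$. Choose forms $w_i\in\Lambda^{k_i}$, and let
$$\rho:H^*(\T^d\times Y;\R)\to\Lambda$$
be the algebra homomorphism that is the identity on $H^*(\T^d;\R)$ and sends $c_i$ to $w_i$.

\begin{prop}\label{model}
There are a soft shift space $X$ and a map $f:\Omega_X\to\T^d\times Y$ over $\T^d$ such that:
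\begin{itemize}
\item[(i)] for every $A$, the map $f^*:H^j(\T^d\times Y;A)\to H^j(X;A)$ is bijective for $j<d$, and its image contains $N(X;A)$ for $j=d$;
\item[(ii)] $\RS_\mu\circ f^*=\rho$ for every measure $\mu$ on $X$.
\end{itemize}
If the set $\{w_i\}$ is $F$-integral, $X$ is $F$-admissible.
\end{prop}

A point of $X$ will be a simplicial map $\R^d\to Y$, together with bounded primitives for the differences between the $w_i$ and the pull-backs of the $c_i$.

We use standard facts on simplicial sets from \cite{May}. The cohomology of a simplicial space means sheaf cohomology with constant coefficients $A$. If the spaces of simplices are compact and totally disconnected, it is computed by locally constant cochains. We also use proper descent \cite[\S5.3]{De}: if $B_\bullet\to S$ is an augmented simplicial compact Hausdorff space all of whose matching maps are surjective, then $H^*(S;A)=H^*(B_\bullet;A)$.

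\begin{lem}\label{triv}
Let $U\to V$ be a map of simplicial compact Hausdorff spaces that is a trivial Kan fibration of the underlying simplicial sets. Then it induces an isomorphism in cohomology.
\end{lem}

\begin{proof}
Let $B_{p,q}$ be the compact space of maps $\Delta^p\times\Delta^q\to U$ whose composite with $U\to V$ factors through the projection to $\Delta^q$. For fixed $q$, proper descent applies to $B_{\bullet,q}\to V_q$, so $B$ has the cohomology of $V$. For fixed $p$, a contraction of $\Delta^p$ shows that $U=B_{0,\bullet}\to B_{p,\bullet}$ is a homotopy equivalence of simplicial spaces. So restriction to $B_{0,\bullet}$ identifies the cohomology of $B$ with that of $U$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Assume first that $Y$ has finitely many factors.

\smallskip
\noindent{\it Step 1: a compact model of $\T^d\times Y$.}
Let $K=\prod_iK(\Z,k_i)$ be the simplicial group whose $p$-simplices are the families $z=(z_i)$ of normalized integral $k_i$-cocycles on $\Delta^p$. The product is finite in each degree. The $c_i$ define a rational equivalence $Y\to K$, which we represent, factor by factor, by a minimal Kan fibration. Its fibre is a connected minimal complex with finite homotopy groups. It therefore has one vertex and finitely many simplices in each degree. Minimal fibrations are fibre bundles, so each $Y_p\to K_p$ has finite fibres.

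Put $\bT=\bR/\Z^d$. By integration, each $w_i$ is a normalized real cocycle on $\bT$. Let $P$ be the simplicial manifold whose $p$-simplices are the triples $(\sigma,z,a)$, where $\sigma\in\bT_p$, $z\in K_p$, and $a=(a_i)$ is a family of normalized real $(k_i-1)$-cochains on $\Delta^p$ with
\begin{equation}\label{eq}
z_i+\delta a_i=\sigma^*w_i .
\end{equation}
For given $(\sigma,z)$ the solutions form a nonempty affine space. So $P\to\bT\times K$ is a homotopy equivalence in each degree.

The contractible simplicial group of integral cochains $b=(b_i)$ acts freely and properly on $P$ by $(z,a)\mapsto(z-\delta b,a+b)$. The quotient map $P\to\bar P$ is thus an isomorphism in cohomology. The space $\bar P_p$ consists of the pairs $(\sigma,a\bmod1)$ with $\delta a\equiv\sigma^*w\bmod 1$, and is compact.

Define $P'$ in the same way as $P$, except that the values of the $a_i$ are now infinite binary sequences, with the zero sequence on degenerate simplices. Equation \eqref{eq} is imposed on the numbers in $[0,1]$ that these sequences represent. Each $P'_p$ is compact and totally disconnected. The composite $P'\to P\to\bar P$ is a trivial fibration, because a lift amounts to an independent choice of a binary expansion on each nondegenerate $(k_i-1)$-face. By Lemma \ref{triv}, $P'\to P$ is an isomorphism in cohomology, and hence so is $P'\to\bT\times K$.

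Let $E=P'\times_KY$, which is again compact and totally disconnected in each degree. Keeping $\sigma$, $z$ and finitely many digits of $a$ exhibits $P'$ as a projective limit of degreewise finite simplicial sets over $\bT\times K$. Pull the fibration $Y\to K$ back to each of them, and take the direct limit of the Serre spectral sequences. The coefficient systems are constant, since $K$ is simply connected. Comparison with the spectral sequence of $\bT\times Y\to\bT\times K$ gives
\begin{equation}\label{E}
H^*(\bT\times Y;A)\cong H^*(E;A).
\end{equation}

\smallskip
\noindent{\it Step 2: the shift space.}
Let $\tilde E\to\bR$ be the pull-back of $E\to\bT$. Forgetting topologies, it is a Kan fibration, since $E\to P'$ and $P'\to\bar P$ are fibrations and $\bar P\to\bT$ is a principal bundle. Its fibres have one vertex, so they are connected.

Let $X$ be the set of sections of $\tilde E\to\bR$. It is nonempty because $\bR$ is contractible. It is a shift space: the letter at $u$ records the values in $E$ on the simplices with first vertex $u$. Evaluation of sections gives the map $f$. Property (S1) is clear.

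For (S2), let $Q'$ be the union of the unit cubes based at the sites of $Q$, and $Q''$ the union of those based at distance more than $3$ from $Q$. These subcomplexes are disjoint. Since $Q'$ is contractible and the fibres are connected, $x$ and $x'$ are homotopic as sections over $Q'$. Take the constant homotopy over $Q''$, and extend to a homotopy of sections over $\bR$ starting at $x$. Its other end is the required configuration.

\smallskip
\noindent{\it Step 3: proof of (i).}
Let $J^q$ be the contractible simplicial set whose $p$-simplices are all sequences $(j_0,\dots,j_p)$ in $\{0,\dots,q\}$. Let $X_q$ be the shift space of maps $\bR\times J^q\to\tilde E$ over $\bR$. These form a simplicial shift space with $X_0=X$. An element $t\in\Sigma$ defines a self-map of $\bR\times J^q$, given on vertices by $(u,j)\mapsto(u,t(u)j)$. Composition with these self-maps is a homotopy from the identity of $X_q$ to a retraction onto $X_0$. So Lemma \ref{simp} applies.

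By the Eilenberg--Zilber theorem, $H^*(X_\bullet;A)$ is the cohomology of the simplicial space $q\mapsto(\bR_q\times X_q)/\Z^d$. Consider the simplicial map
$$\bR_q\times X_q\to\tilde E_q,\qquad(\sigma,x)\mapsto x\bigl(\sigma,(0,1,\dots,q)\bigr).$$
We claim that it is a trivial fibration. Let $\partial J^q$ consist of the sequences that omit some value. A lifting problem for $\partial\Delta^q\subset\Delta^q$ asks to extend to $\bR\times J^q$, over $\bR$, a map given on
$$(\bR\times\partial J^q)\cup_{\partial\Delta^q}\Delta^q ,$$
where $\Delta^q$ is the simplex $(\sigma,(0,\dots,q))$. The inclusion $\partial\Delta^q\subset\partial J^q$ is a weak equivalence: both are covered by $q+1$ faces, and corresponding intersections are both contractible or both empty. The displayed subcomplex is therefore contractible, as is $\bR\times J^q$. The extension exists because $\tilde E\to\bR$ is a Kan fibration. This proves the claim.

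Dividing by $\Z^d$ and using Lemma \ref{triv}, we obtain $H^*(E;A)\cong H^*(X_\bullet;A)$. Together with \eqref{E} and Lemma \ref{simp}, this proves (i).

\smallskip
\noindent{\it Step 4: conclusion.}
By \eqref{eq}, $f^*c_i$ is represented by $w_i-\delta a_i$, where the cochain $a_i$ depends continuously on $x$. By invariance, the coefficients of $\delta a_i$ have integral zero. Thus $\RS_\mu f^*c_i=w_i$. Now (ii) follows from (R1) for ergodic $\mu$, and from the ergodic decomposition in general.

If $Y$ has infinitely many factors, take the product of the shift spaces of the factors. It is soft, since $r$ is the same for all of them. Its cohomology is the direct limit over finite subproducts, and a null function comes from a null function on such a subproduct. So (i) and (ii) persist.

Finally, by (ii) and Lemma \ref{mean}, the classes of $f^*H^d(\T^d\times Y;\Z)$ are null. By (i) they make up all of $N(X)$. If $\{w_i\}$ is $F$-integral, their means lie in $F$. A null class modulo $p$ also comes from $\T^d\times Y$, whose integral cohomology is torsion-free, so it lifts to $N(X)$.
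\end{proof}

\section{Strictly ergodic projective limits}\label{S5}

For a partition $\Pp$ of $X$ into nonempty clopen sets, let $C(\Pp)\subset\R^\Pp$ be the convex set of the vectors $(\mu(B))_{B\in\Pp}$, as $\mu$ runs over all measures. We use the $\ell^1$-norm on $\R^\Pp$.

\subsection{One step}

\begin{prop}\label{step}
Let $X$ be soft, $\Pp$ a clopen partition, $\nu$ a point of the relative interior of $C(\Pp)$, and $\varepsilon>0$. Let finitely many moves of $X$ be given. There are a soft shift space $X'$ and a map $\psi:X'\to X$ such that:
\begin{itemize}
\item[(1)] $\psi$ induces an isomorphism on $\bh^*(\,\cdot\,;A)$ for all $A$, and $H^d(X')/N(X')$ has infinite rank;
\item[(2)] every orbit in $\psi(X')$ meets every atom of $\Pp$;
\item[(3)] the vectors $(\mu'(\psi^{-1}B))_{B\in\Pp}$, for $\mu'$ a measure on $X'$, lie within $\varepsilon$ of $\nu$ and cover a neighbourhood of $\nu$ in $C(\Pp)$;
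\item[(4)] each given move has the same effect on the atoms of $\Pp$ as the image of some move of $X'$;
\item[(5)] the subshift of $\Pp$-names of points of $\psi(X')$ has entropy less than $\varepsilon$.
\end{itemize}
\end{prop}

\begin{proof}
{\it Patterns.} Choose $\nu_1,\dots,\nu_s\in C(\Pp)$, within $\varepsilon/2$ of $\nu$, whose convex hull is a neighbourhood of $\nu$ in $C(\Pp)$. Let $Q$ be a cube of large side $\ell$. There is $x_i\in X$ along which the frequencies of the atoms in $Q$ are $\nu_i+o(1)$ as $\ell\to\infty$. To obtain it, approximate a measure giving $\nu_i$ by a convex combination of ergodic measures, and glue together typical cubes of side about $\sqrt\ell$ in the corresponding proportions.

Near the centre of $Q$, glue into each $x_i$ a fixed finite collection of well separated boxes. They are to display every atom of $\Pp$, and the first term of every given move, with wide margins. Let $\Gg$ consist of the patterns $x_i|_Q$ and of the patterns obtained from $x_1|_Q$ by performing one of the given moves. Its cardinality is bounded independently of $\ell$.

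\smallskip
\noindent{\it Markers.} Take $R\gg\ell$, and join two distinct sites if their distance is at most $R$. This graph has some degree $b$. Let $M$ be the subshift of its proper colourings with $3b+1$ colours. It is soft, by greedy colouring.

The two projections $M\times M\to M$ are homotopic. Indeed, given $(c,c')$, define a colouring $c''$ by running through the colour classes of $c$ in order. Give each site the least colour not taken at any of its neighbours by $c$, by $c'$, or by the part of $c''$ already defined. This is a map $M\times M\to M$. Every site-by-site mixture of $c$ with $c''$, or of $c'$ with $c''$, is a proper colouring, which gives the two homotopies needed. By Lemma \ref{desc}, $X\times M\to X$ induces an isomorphism on $\bh^*$.

Running through the colour classes of $c\in M$ also selects, by a local rule, a maximal set of pairwise nonadjacent sites. Its Voronoi cells are convex and uniformly bounded, and contain Euclidean balls of radius $R/2$. In the cell of a selected site $u$, take those cubes $Q+u+(\ell+5r)v$, $v\in\Z^d$, whose $3r$-neighbourhood lies in the interior of the cell. Call them the {\it cores} of $c$. Their $r$-neighbourhoods are more than $2r$ apart. As $\ell$ and $R/\ell$ tend to infinity, the cores cover a proportion $1-o(1)$ of each cell.

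\smallskip
\noindent{\it The new space.} Let $X'$ be the set of $(x,c,y)\in X\times M\times X$ such that $y$ shows a pattern of $\Gg$ on every core of $c$, and $y=x$ outside the $r$-neighbourhoods of the cores. Put $\psi(x,c,y)=y$.

For given $(x,c)$, choosing $y$ amounts to making one independent choice at each core, by (S1). The set of choices depends only on $(x,c)$ near that core, and by (S2) it allows every pattern of $\Gg$. Hence $X'\to X\times M$ is onto, and moves lift. It also follows that $X'$ is soft: its definition is local, and to glue two points one glues their pairs $(x,c)$ around a larger box and makes new choices at the cores near the seam.

Two points over the same $(x,c)$ can be mixed core by core, according to the value of $t\in\Sigma$ at the first site of the core. So Lemma \ref{desc} applies to $X'\to X\times M$. Mixing $x$ with $y$ in the same way shows that $\psi$ is homotopic to $(x,c,y)\mapsto x$. Therefore $\psi$ induces an isomorphism on $\bh^*$.

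Properties (2) and (4) hold by the choice of $\Gg$. Each vector in (3) lies within $o(1)$ of the convex hull of the $\nu_i$. The points that use $x_i|_Q$ on every core form a nonempty closed invariant set, and a measure on it gives a vector $\nu_i+o(1)$ of $C(\Pp)$. By convexity, (3) holds when $\ell$ and $R/\ell$ are large.

The $\Pp$-name of $y$ is determined by the selected sites, which have density $o(1)$, by one of boundedly many patterns per core, and by its symbols on a proportion $o(1)$ of the sites. This gives (5). Finally, replace $X'$ by $X'\times\Sigma$. By Lemma \ref{hom}, this provides the infinite rank and keeps the other properties.
\end{proof}

\subsection{The limit}

\begin{teo}\label{limit}
Let $X$ be $F$-admissible. There is a strictly ergodic Cantor system $X_\infty$ with $F(X_\infty)=F$, and a continuous equivariant map $X_\infty\to X$ that induces isomorphisms on $H^j$ for $j<d$. All subshift factors of $X_\infty$ have zero entropy, and one of them is free.
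\end{teo}

\begin{proof}
{\it Step 1: the group attached to a partition.} Let $Z$ be any $F$-admissible space, $\Pp$ a clopen partition of $Z$, and $N=N(Z)$. Let $D\subset H^d(Z)$ consist of the classes that have a nonzero multiple in the group generated by $N$ and the atoms of $\Pp$. The group $D/N$ has finite rank, and its elements are separated by the effects of moves. Finitely many moves then suffice to separate them, so $D/N$ is free of finite rank.

The effects of moves generate ${\rm Hom}(D/N,\Z)$. Otherwise there would be a prime $p$ and a class $h\in D\setminus(pD+N)$ that is null modulo $p$. By admissibility, $h=h_0+ph'$ with $h_0\in N$ and $h'\in H^d(Z)$. But then $h'\in D$, a contradiction.

The homomorphisms $D\to\R$ that restrict to the mean on $N$ form a finite-dimensional affine space. They are determined by their values on the atoms, so we may regard $C(\Pp)$ as a subset of this space. By Lemma \ref{mean}, no nonconstant affine function is constant on $C(\Pp)$. Thus $C(\Pp)$ has nonempty interior.

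\smallskip
\noindent{\it Step 2: induction.} Enumerate $F=\{f_1,f_2,\dots\}$. We construct $F$-admissible spaces $X_k$, partitions $\Pp_k$ with groups $N_k\subset D_k$ as in Step 1, and interior points $\nu_k$ of $C(\Pp_k)$ with $\nu_k(D_k)\subset F$.

Start with $X_1=X\times\Sigma$ and a partition $\Pp_1$ that determines the coordinate $t(0)$ of $\Sigma$. A suitable $\nu_1$ exists, because $F$ is dense, $D_1/N_1$ is free, and means lie in $F$.

Given the data at stage $k$, apply Proposition \ref{step} with $\varepsilon=1/k$ and with moves whose effects generate ${\rm Hom}(D_k/N_k,\Z)$. We obtain $\psi_k:X_{k+1}\to X_k$. By (1), $X_{k+1}$ is $F$-admissible and $\psi_k^*$ identifies $N_k$ with $N_{k+1}$. By (4), the map
$$\psi_k^*:D_k/N_k\to H^d(X_{k+1})/N_{k+1}$$
is split injective.

It follows inductively that the pull-back of $t(0)$ to $X_{k+1}$ is not null. So some move of $X_{k+1}$ changes the image in $\Sigma$. Two distinct configurations that differ at finitely many sites have no common nonzero period. Hence for each $u\neq0$ the clopen set $\{t(0)\ne t(u)\}$ has nonempty preimage in $X_{k+1}$.

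Choose $\Pp_{k+1}$ to refine $\psi_k^{-1}\Pp_k$, to determine $t(u)$ for $|u|\le k$, and to have atoms whose images in $X_1,\dots,X_{k+1}$ have diameter less than $1/k$. Taking it fine enough, we also have, by (1),
$$D_{k+1}=\psi_k^*D_k\oplus\Z^m\quad\text{with }m\ge2 .$$
The extensions of $\nu_k$ to $D_{k+1}$ are parametrized by $\R^m$. The convex set $C(\Pp_{k+1})$ has nonempty interior, and by (3) its projection covers a neighbourhood of $\nu_k$. So the extensions that lie in its interior contain a product of open intervals $I_1\times\dots\times I_m$.

Take an integer $a$ such that $aI_1$ has length greater than $1$. The set of $s\in I_1$ with $f_k-as\in I_2+\Z$ is open and nonempty, so it contains some $s_1\in F$. Take $s_2\in I_2\cap(f_k-as_1+\Z)$, and any $s_j\in I_j\cap F$ for $j>2$. These values define $\nu_{k+1}$. Since the constant function $1$ is null, we have
$$f_k\in\nu_{k+1}(D_{k+1})\subset F.$$

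\smallskip
\noindent{\it Step 3: passage to the limit.} Let $X_\infty=\varprojlim(X_k,\psi_k)$. The preimages of the atoms of the $\Pp_k$ form a basis of its topology. By (2), every orbit meets all of them. So $X_\infty$ is minimal, and its image in $\Sigma$ is a free subshift. In particular $X_\infty$ is a Cantor set with a free action.

Let $\mu$ be a measure on $X_\infty$. By (3), its vector on $\Pp_k$ is within $1/k$ of $\nu_k$. For $j\le k$, its vector on $\Pp_j$ is then within $1/k$ of $\nu_j$. Letting $k\to\infty$, we see that $\mu$ agrees with $\nu_j$ on $\Pp_j$, hence on $D_j$, for every $j$. Thus $\mu$ is unique and $F(X_\infty)=\bigcup_j\nu_j(D_j)=F$.

The statement on entropy follows from (5). The statement on cohomology follows from (1), since $H^j(X_\infty)=\varinjlim H^j(X_k)$.
\end{proof}

\section{From Cantor systems to tilings}\label{S6}

\begin{prop}\label{code}
Let $X$ be a strictly ergodic Cantor system whose subshift factors have zero entropy, and which has a free subshift factor. Then there is a free strictly ergodic subshift $\hat X$ with $F(\hat X)=F(X)$ and $G(\hat X)=G(X)$.
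\end{prop}

\begin{proof}
Write $X=\varprojlim Z_k$, where the $Z_k$ are subshift factors and $Z_0$ is free. We build subshifts $Z_0\times\Sigma=T_0\supset T_1\supset\cdots$ of the following kind.

A point $z\in Z_k$ determines, by a local rule, a relatively dense family of disjoint sets of sites of bounded diameter, called {\it switches}. It also determines two binary fillings of each switch, its {\it states} $0$ and $1$, and a bit at every other site. The subshift $T_k$ consists of the pairs formed by the image of $z$ in $Z_0$ and the element of $\Sigma$ obtained from an arbitrary choice of states. We require that:
\begin{itemize}
\item[(i)] $z$ and the states can be recovered from the point of $T_k$ by a local rule, and the resulting maps $T_k\to Z_k$ are compatible;
\item[(ii)] for $k\geq1$, changing the state of one switch has effect $0$ on the number of occurrences of each cubical pattern of side $k$.
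\end{itemize}
For $k=0$, every site is a switch.

Suppose that $T_k$ is built. Define the {\it type} of a switch, up to translation, by its shape, its two fillings, and the pattern within distance $k+1$ of it when all states are $0$. There are finitely many types. So there is $L$ such that every ball of radius $L$ contains two switches of the same type whose $(k+1)$-neighbourhoods are disjoint and lie in the ball.

Since $Z_0$ is free and minimal, the occurrences of a large pattern of $Z_0$ form a relatively dense set whose points are as far apart as we wish. Consider its Voronoi cells, breaking ties lexicographically. In the ball of radius $L$ about the centre of each cell, select two switches as above by a local rule. Their union is a new switch, whose two states are $(0,1)$ and $(1,0)$. Give state $0$ to all other old switches that meet the ball. This ensures (ii) for $k+1$.

The number of remaining old switches contained in a cell $V$ is at least $\eta|V|$, where $\eta>0$ does not depend on the separation of the centres once that is large. The number of patterns of $Z_{k+1}$ on $V$ is $2^{o(|V|)}$, because the entropy is zero and $V$ is convex with large inradius. For each of the finitely many shapes of cells, fix an injection of these patterns into the binary words of length $\lfloor\eta|V|\rfloor$. Given $z\in Z_{k+1}$, write the word of $z|_V$ into the remaining switches of $V$, in lexicographic order. Give state $0$ to every old switch not yet used. This defines $T_{k+1}$, and (i) holds.

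Let $T_k^0\subset T_k$ be the set where all states are $0$. It is a factor of $X$, hence strictly ergodic. By (ii), every measure on $T_k$ gives the patterns of side $k$ the frequencies they have in $T_k^0$. Therefore $\bigcap T_k$ carries a unique measure. Its support $\hat X$ is a strictly ergodic subshift. By (i) and the minimality of $X$, it factors onto $X$. So it is free, $F(X)\subset F(\hat X)$, and $G(X)\subset G(\hat X)$.

In a strictly ergodic subshift, a pattern occurs if and only if it has positive frequency. So $\hat X$ and $T^0_k$ have the same patterns of side $k$, with the same frequencies. Their $k$th approximating complexes therefore coincide and carry the same cycle. Every class in the cohomology or $K$-theory of $\Omega_{\hat X}$ comes from one of these complexes. By (R2), every frequency or gap label of $\hat X$ is then one of some $T_k^0$, and hence one of $X$.
\end{proof}

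\section{$K$-theory and gap-labelling}\label{S7}

\begin{teo}\label{real}
Let $Y$, $w_i$ and $\rho$ be as in Section \ref{S4}, with $\{w_i\}$ $F$-integral. There is a free strictly ergodic subshift with frequency module $F$ and with group of gap labels
$$F+\bigl[\rho(\ch K^*(Y))\bigr].$$
\end{teo}

\begin{proof}
Proposition \ref{model} and Theorem \ref{limit} give a system $X_\infty$ with frequency module $F$, and a map $f$ from its suspension $\Omega$ to $\T^d\times Y$. This map induces isomorphisms on integral cohomology below degree $d$, and $\RS_\mu\circ f^*=\rho$. By Proposition \ref{code}, it is enough to compute $G(X_\infty)$.

Consider the Atiyah--Hirzebruch spectral sequence of $\Omega$, the direct limit of those of its approximating complexes. Let $\xi\in K^d(\Omega)$ have filtration $j<d$. Its leading term is represented by a class of $H^j(X_\infty)$, which comes from $\T^d\times Y$. That space has torsion-free cohomology, so its spectral sequence degenerates, and the class is the leading term of an element of $K^d(\T^d\times Y)$. Subtracting the pull-back of this element from $\xi$ raises the filtration.

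It follows that $K^d(\Omega)$ is generated by $f^*K^d(\T^d\times Y)$ and by the elements of filtration $d$. The latter come from wedges of $d$-spheres, so their Chern characters are integral and their labels lie in $F$. By (R2),
$$G(X_\infty)=F+\rho\bigl(\ch^{(d)}K^d(\T^d\times Y)\bigr).$$
Finally, $K^*(\T^d\times Y)=K^*(\T^d)\otimes K^*(Y)$ and $\ch K^*(\T^d)=\Lambda_\Z$. Multiplication by the monomials of $\Lambda_\Z$ brings each coefficient of a form, up to sign, into the top degree. This gives the stated formula.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Clearly (b) implies (a).

Let $d=2n+1$. On $K^1$, the component $\ch^{(d)}$ is $\pm1/n!$ times an integral class, the desuspension of the Chern class $c_{n+1}$. With (R2), this shows that (a) implies (c).

Assume (c). If $d=1$, apply Theorem \ref{real} with $Y$ a point. Otherwise take one copy of $SU$ for each $g\in G$. Send its generator of degree $d$ to $n!\,g\in\Lambda^d$, and its other generators to $0$. This family is $F$-integral. The tautological class of the copy indexed by $g$ has $\rho\ch=\pm g$. On the other hand, $\rho$ sends $H^d(Y;\Z)$ into $n!\,G$ and vanishes on $H^j(Y)$ for $0<j<d$. Hence $F+[\rho(\ch K^*(Y))]=G$, and Theorem \ref{real} gives (b).

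Let $d=2n$, and assume (a). By (R1), $\Kk=\RS_\mu\ch K^0(\Omega_X)$ is a $\lambda$-ring of forms, and every product of its Chern forms is the image of an integral class. So its Chern forms make up an $F$-integral set. Since $\Kk$ contains the even part of $\Lambda_\Z$, the group $[\Kk]$ is the group of top coefficients of $\Kk$, which is $G$ by (R2). This proves (c).

Assume (c). The ring $\Kk$ is countable. Take one copy of $BU$ for each $\kappa\in\Kk$, and send its Chern classes to the Chern forms of $\kappa$. Then $\rho\ch$ is a homomorphism of $\lambda$-rings that sends the tautological class of this copy to $\kappa-\kappa_0$. The tautological classes generate $K^0(Y)$ as a $\lambda$-ring, modulo elements of filtration greater than $d$, and $K^1(Y)=0$. So $\rho(\ch K^*(Y))=\Kk$, and Theorem \ref{real} gives (b).

It remains to treat tilings. Dilating the cubical tilings given by (b) produces all the pairs $(\alpha F,\alpha G)$. Conversely, by Sadun and Williams \cite{SW}, a change of the shapes of the tiles gives a leaf-preserving homeomorphism from the hull of a perfect tiling to the suspension of a $\Z^d$-subshift, which is then free and minimal. It carries an ergodic transverse measure to an ergodic transverse measure, and preserves its pairing with $H^d$ up to sign. After normalizing the measure, both groups have been multiplied by the same positive constant.
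\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
For odd $d$ the statement is contained in Theorem \ref{T2}. Let $d=2n$ and $\xi\in K^0(\Omega_X)$. Define integral classes $v_i$ of degree $2i$, the Witt coordinates of the total Chern class, by
$$\sum_{i\ge0}(-1)^ic_i(\xi)\,t^i=\prod_{i\ge1}(1-v_it^i).$$
Taking logarithms and comparing the coefficients of $t^n$ gives
\begin{equation}\label{witt}
(n-1)!\,\ch^{(d)}\xi=\sum_{m\mid n}\frac{v_{n/m}^{\,m}}{m}.
\end{equation}
By (R1), the forms $\RS_\mu v_i$ are $F$-integral, and $\RS_\mu$ commutes with taking powers. So $G(X)\subset F_d$ by (R2).

Conversely, let $m\mid n$ and let $w\in\Lambda^{2n/m}$ be $F$-integral. Apply Theorem \ref{real} to $Y=BU$, sending $c_{n/m}$ to $-(-1)^{n/m}w$ and the other Chern classes to $0$. Then $v_{n/m}$ is sent to $w$ and the other $v_i$ to $0$. By \eqref{witt}, the resulting subshift, which has frequency module $F$, has the gap label $w^m/(m\,(n-1)!)$. These numbers generate $F_d$.
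\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
(i) By Theorem \ref{T1}, the condition to be expressed is $F_d=F$. Since $F_d$ contains $F/\lfloor\frac{d-1}2\rfloor!$, it forces $F=pF$ for all primes $p<d/2$. This divisibility removes every denominator in the definition of $F_d$, unless $n=d/2$ is a prime. In that case the generators with $m=n$ remain, and they are the Pfaffians.

(ii) Only $d=2n$ needs an argument. Monomials of positive even degree commute and have square zero. So for $w\in\Lambda^{2n/m}$, the number $w^m/m!$ is a polynomial with integer coefficients in the coefficients of $w$. If $F$ is a ring, it follows that $F_d=F/(n-1)!$. Conversely, if $(n-1)!\,G\subset F$, then $\Kk=\Z\oplus G\,e_1\cdots e_d$ is a $\lambda$-ring of forms. Its only nonzero Chern forms of positive degree are the elements of $(n-1)!\,G\subset\Lambda^d$, so Theorem \ref{T2} applies.

(iii) Given $\Kk$ as in (c), its degree two components form an $F$-integral group $W$, and $\kappa_2=\Pf(\kappa_1)-c_2(\kappa)$ with $c_2(\kappa)\in F$. So $G$ has the stated form. Conversely, given $W$, let $\Kk$ be the $\Z$-span of the forms $\exp w$, $w\in W$. Its Chern forms lie in the ring generated by $W$, and $F+[\Kk]$ is the stated group.

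(iv) An $F$-integral $2$-form can be written $w=w'+\theta w''$ with $w',w''\in\Lambda^2_\Z$. Then $\Pf(w)\equiv\Pf(w'')\,\theta^2$ modulo $F$, and $2\Pf(w)=w^2\in F$. By (iii), $G/F$ lies in the subgroup of elements of order at most $2$ in the cyclic group generated by $\theta^2$ in $\R/F$. The order of $\theta^2$ in $\R/F$ is finite exactly when $\theta$ is quadratic, and it is then the leading coefficient $a$. So $G=F$ unless $\theta$ is quadratic and $a$ is even. In that case the only other possibility is $F+\frac a2\theta^2\Z$. It is realized by the group $W$ generated by $\theta\,e_1e_2+\frac a2\theta\,e_3e_4$, while $W=0$ realizes $F$.
\end{proof}

\end{document}
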